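# Approximating Densest $k$-Subgraph within $n^{1/2-\varepsilon}$ Requires Large Linear Programs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The densest $k$-subgraph problem can be approximated within $n^{1/4+\varepsilon}$ in polynomial time, and the known integrality gaps for the Sherali–Adams and sum-of-squares hierarchies have the same exponent $1/4$. We determine the exponent for arbitrary polynomial-size linear programming (LP) relaxations, in the sense of extended formulations, and show that it is $1/2$. Every LP relaxation with integrality gap at most $n^{1/2-\varepsilon}$ has $2^{n^{\Omega(\varepsilon)}}$ inequalities, while a basic relaxation has gap $O(\sqrt n)$. More precisely, for every $k$, the best gap at polynomial size is $\min\{k,n/k\}$ up to a factor $O(\log^3 n)$. The bound is unconditional. The same proof gives the optimal exponent, again $1/2$, for Max 2-CSP, for unique games and for the Grothendieck problem.

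**Keywords:** Densest $k$-subgraph, Extended formulations, Grothendieck problem, Integrality gaps, Unique games.

## 1 Introduction

Given a graph $G$ on $[n]=\{1,\dots,n\}$ and an integer $2\le k\le n$, the *densest $k$-subgraph* problem asks for a set $S$ of $k$ vertices that maximizes the number $e_G(S)$ of edges inside $S$. We write $\mathrm{OPT}(G)$ for the maximum. A basic relaxation has a variable for each vertex and for each unordered pair of vertices:

$$
\begin{array}{rll}
\max & \sum_{uv\in E(G)} x_{uv}\\[2pt]
\text{s.t.} & \sum_{u} x_u=k\\[2pt]
& \sum_{v\ne u}x_{uv}=(k-1)x_u & \forall u\\[2pt]
& 0\le x_{uv}\le x_u\le 1 & \forall u\ne v .
\end{array}\tag{1.1}
$$

Its integrality gap is $O(\sqrt n)$; see Section 5.

Polynomial-time algorithms do much better. Feige, Kortsarz and Peleg [15] obtained an exponent slightly below $1/3$. Bhaskara, Charikar, Chlamtáč, Feige and Vijayaraghavan [3] reached $n^{1/4+\varepsilon}$ in time $n^{O(1/\varepsilon)}$. The latter algorithm can be phrased as the rounding of an LP whose constraints depend on the input graph.

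This raises a polyhedral question. Can (1.1) be strengthened, with polynomially many additional variables and inequalities, so that its gap drops to about $n^{1/4}$? We show that no strengthening of this kind improves the exponent $1/2$ at all.

### Contribution

We use the model of LP relaxations of [10, 12]. For fixed $n$ and $k$, a relaxation consists of three ingredients.

- **A polyhedron** $Q\subseteq\mathbb R^d$, of any dimension.
- **A point** $\xi^S\in Q$ for each $k$-subset $S\subseteq[n]$.
- **An affine function** $\ell_G$ for each graph $G$ on $[n]$, with $\ell_G(\xi^S)=e_G(S)$ for all $S$.

Its *size* is the number of inequalities describing $Q$. Equations are free, and nothing is assumed about the coefficients or the time needed to find them. Put $\mathrm{LP}(G)=\sup_Q\ell_G$. The *integrality gap* is the largest ratio $\mathrm{LP}(G)/\mathrm{OPT}(G)$ over graphs with at least one edge. As in (1.1), the graph enters only through the objective.

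**Theorem 1.1.** *There is a constant $c>0$ such that, for all $2\le k\le n$ and $R\ge1$, every LP relaxation of densest $k$-subgraph of size at most $R$ has integrality gap at least*

$$
\frac{c\,\min\{k,\,n/k\}}{\log n\cdot\log^2(Rn)} .
$$

*The relaxation (1.1) has size $O(n^2)$ and integrality gap at most $\min\{k,\,6n/k\}$.*

For $k=\lfloor\sqrt n\rfloor$ this has three consequences.

1. Every polynomial-size relaxation has gap $\Omega(\sqrt n/\log^3 n)$.
2. For fixed $\varepsilon>0$, a gap of $n^{1/2-\varepsilon}$ requires size $2^{\Omega(n^{\varepsilon/2}/\sqrt{\log n})}$. In particular, a gap of $n^{1/4}$ requires size $2^{n^{1/8-o(1)}}$.
3. After $t$ rounds of Sherali–Adams applied to (1.1), the gap is still $\Omega(\sqrt n/(t^2\log^3 n))$.

The proof applies to two other quadratic problems. An instance of *Max 2-CSP* has $\nu$ variables over an alphabet of size $q$, with at most one constraint on each pair of variables, and the goal is to satisfy as many constraints as possible. It is a *unique game* if every constraint is a bijection. The *Grothendieck problem* is to maximize $\sum_{i,j}A_{ij}s_it_j$ over $s,t\in\{\pm1\}^m$, given a real $m\times m$ matrix $A$.

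**Theorem 1.2.** *There is a constant $c>0$ such that the following hold for all $R\ge 1$.*

*(i) For $\nu\ge4$ and $q\ge2$, every LP relaxation of Max 2-CSP of size at most $R$ has gap at least $c\min\{\nu,q\}/(\log q\cdot\log^2(R\nu))$, even on unique games. There is a relaxation of size $O(\nu^2q^2)$ with gap at most $\min\{\nu,4q\}$.*

*(ii) For $m\ge2$, every LP relaxation of the Grothendieck problem of size at most $R$ has gap at least $c\sqrt m/\log^2(Rm)$. There is a relaxation of size $2m^2$ with gap at most $\sqrt{3m}$.*

In terms of the usual parameter $N=\nu q$, the worst case in (i) is $N^{1/2}$ up to logarithmic factors. For the problem in (ii), a semidefinite relaxation has constant gap by Grothendieck's inequality; see [1].

### Related work

Lower bounds for relaxations of densest $k$-subgraph have concentrated on hierarchies. Bhaskara, Charikar, Guruswami, Vijayaraghavan and Zhou [4] proved a gap of $\Omega(n^{1/4}/\log^3n)$ for $\Omega(\log n/\log\log n)$ rounds of Sherali–Adams. Chlamtáč and Manurangsi [13] gave further Sherali–Adams gaps matching the log-density threshold of [3]. Jones, Potechin, Rajendran and Xu [17] obtained $n^{1/4-\varepsilon}$ for sum-of-squares. On the computational side, Manurangsi [20] ruled out a factor $n^{1/(\log\log n)^{O(1)}}$ under the Exponential Time Hypothesis.

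Lower bounds for arbitrary LPs go back to Yannakakis [22]. Braun, Fiorini, Pokutta and Steurer [7] proved a gap of $n^{1/2-\varepsilon}$ for the clique problem, and Braverman and Moitra [11] improved it to $n^{1-\varepsilon}$. Their objectives have negative coefficients, which densest $k$-subgraph does not allow. Chan, Lee, Raghavendra and Steurer [12] and Kothari, Meka and Raghavendra [18] showed how to turn Sherali–Adams gaps for constraint satisfaction into gaps for all small LPs. Braun, Pokutta and Roy [9] proved LP-hardness of unique games within every constant factor. The transfer theorems of [12, 18] increase the number of variables at least polynomially, so they do not preserve the exponent of a polynomial gap. To our knowledge, no gap with exponent above $1/4$ was known for general LP relaxations of densest $k$-subgraph.

Several ingredients of our proof have predecessors. Comparing the mass of a rectangle under a planted and an unplanted distribution is the corruption method of Razborov [21], applied to approximate formulations in [7]. Hellinger distance is used for such comparisons in [2, 8]. Fawzi [14] used hypercontractivity for quadratic polynomials to bound polyhedral approximations of the semidefinite cone. Lemma 3.2 is a simple relative of the moment inequalities for degenerate $U$-statistics of Giné, Latała and Zinn [16].

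### Outline

Section 3 treats random unique games on $K_{m,m}$. We compare a uniformly random pair of a game and an assignment with a pair in which one random constraint is forced to hold. Forcing a constraint lowers the expected slack by at least $1/2$. On the other hand, each significant term of a nonnegative factorization loses at most an $O(\log^2(Rm)/m^2)$ fraction of its mass. The expected slack must therefore be nearly $m^2$.

The essential point is that this estimate does not depend on the alphabet size. In Section 4 we can thus take an alphabet of size $m$. This gives graphs on $2m^2$ vertices with optimum $O(m\log m)$ and LP value nearly $m^2$. Section 5 contains the upper bound of Theorem 1.1, and Section 6 proves Theorem 1.2.

## 2 Preliminaries

Logarithms are natural unless a base is shown. Expectations over finite sets are uniform unless stated otherwise, and $\|X\|_p=(\mathbb E|X|^p)^{1/p}$.

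### 2.1 LP relaxations and factorizations

Consider a maximization problem with a finite set of solutions $z$ and with objectives $\mathrm{val}_I(z)$ indexed by instances $I$. Relaxations are defined as in the introduction, and the gap is taken over instances with positive optimum. We need the easy direction of Yannakakis's factorization theorem [22].

**Lemma 2.1.** *For a relaxation of size at most $R$, there are nonnegative functions $f_t,g_t$ such that, whenever $\mathrm{LP}(I)$ is finite,*

$$
\mathrm{LP}(I)-\mathrm{val}_I(z)=\sum_{t=0}^R f_t(I)\,g_t(z)\qquad\text{for all }z .
$$

*Proof.* Let $s_1(\xi)\ge0,\dots,s_R(\xi)\ge0$ be the inequalities of $Q$, and put $s_0=1$. The affine function $\mathrm{LP}(I)-\ell_I$ is nonnegative on the nonempty polyhedron $Q$. By Farkas' lemma, it agrees on $Q$ with $\sum_t f_t(I)s_t$ for some coefficients $f_t(I)\ge0$. Take $g_t(z)=s_t(\xi^z)$. ∎

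### 2.2 Densities

A *density* on a finite set is a nonnegative function $\varphi$ with $\mathbb E\varphi=1$. We measure its distance from the uniform density by

$$
\delta(\varphi)=\mathbb E(\sqrt\varphi-1)^2=2-2\,\mathbb E\sqrt\varphi .
$$

**Lemma 2.2.** *For densities $\varphi,\psi$ on the same set,*

$$
\text{(a)}\quad \delta(\varphi)\le\mathbb E[\varphi\log\varphi],\qquad\qquad
\text{(b)}\quad \mathbb E[\varphi\psi]\ge1-2\delta(\varphi)-2\delta(\psi).
$$

*Proof.* Part (a) follows from $x\log x\ge2x-2\sqrt x$ for $x\ge0$. For (b), let $d=\mathbb E(\sqrt\varphi-\sqrt\psi)^2$. Then $d\le2\delta(\varphi)+2\delta(\psi)$, and

$$
\mathbb E[\varphi\psi]\ge\big(\mathbb E\sqrt{\varphi\psi}\big)^2=(1-d/2)^2\ge1-d. \qquad ∎
$$

### 2.3 Two moment inequalities

We use the following standard facts. In both, $p\ge2$ is real and the $\epsilon_i$ are independent uniform signs.

**Symmetrization** (see [19, Lemma 6.3]). If $X_1,\dots,X_m$ are independent random variables of mean zero, also independent of the signs, then $\|\sum_iX_i\|_p\le2\|\sum_i\epsilon_iX_i\|_p$.

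**Bonami's inequality** [5]. If $P$ is a real polynomial of degree at most two, then $\|P(\epsilon)\|_p\le(p-1)\|P(\epsilon)\|_2$.

## 3 An LP Lower Bound for Random Unique Games

### 3.1 The games

Let $m,q\ge2$. A *frame* is a family $\sigma=(\sigma_{ij})_{i,j\in[m]}$ of permutations of $\mathbb Z_q$. Throughout this section the frame is fixed and arbitrary.

An *assignment* is a pair $z=(x,y)\in\mathbb Z_q^m\times\mathbb Z_q^m$. Define

$$
L_{ij}(z)=y_j-\sigma_{ij}(x_i).
$$

Each matrix $a\in\mathbb Z_q^{m\times m}$ gives a unique game with the $m^2$ constraints $L_{ij}(z)=a_{ij}$. Let $\mathrm{val}_a(z)$ be the number of these that $z$ satisfies. For every $a$, a random assignment satisfies $m^2/q$ constraints on average.

The next theorem says that any upper bound on the optimum with a short factorization is, on average, far above $m^2/q$.

**Theorem 3.1.** *Let $B\ge2$, and let $u:\mathbb Z_q^{m\times m}\to[0,B]$ satisfy*

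$$
u(a)-\mathrm{val}_a(z)=\sum_{t=0}^Rf_t(a)\,g_t(z)\qquad\text{for all }a,z,
$$

*where all $f_t,g_t$ are nonnegative. Put $p=\log(4(R+1)B)$. Then*

$$
\mathbb E_a\,u(a)\ \ge\ \frac{m^2}{q}+\frac{m^2}{3000\,p^2}.
$$

We prove it in Section 3.4, after three lemmas.

### 3.2 A moment bound independent of the alphabet

For uniform $z$, the value $L_{ij}(z)$ stays uniform when we condition on all of $x$, and also when we condition on all of $y$. This is the property behind the following lemma.

**Lemma 3.2.** *Let $h_{ij}:\mathbb Z_q\to[-1,1]$ have mean zero, and let $s=(\sum_{i,j}\mathbb Eh_{ij}^2)^{1/2}$. For uniform $z$ and $p\ge2$,*

$$
\Big\|\sum_{i,j}h_{ij}(L_{ij}(z))\Big\|_p\le4p\,(s+6p).
$$

*Proof.* We first show that arbitrary mean-zero functions $r_{ij}:\mathbb Z_q\to\mathbb R$ satisfy

$$
\Big\|\sum_{i,j}r_{ij}(L_{ij})\Big\|_p\le4p\,\Big\|\sum_{i,j}r_{ij}(L_{ij})^2\Big\|_p^{1/2}.\tag{3.1}
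$$

Given $y$, the row sums $\sum_jr_{ij}(L_{ij})$ are independent and have mean zero. Symmetrization therefore lets us multiply row $i$ by a random sign $\epsilon_i$, at the cost of a factor $2$. Given $x$ and these signs, the column sums $\sum_i\epsilon_ir_{ij}(L_{ij})$ are independent and have mean zero. A second symmetrization bounds the left side of (3.1) by

$$
4\,\Big\|\sum_{i,j}\epsilon_i\epsilon'_j\,r_{ij}(L_{ij})\Big\|_p .
$$

Now apply Bonami's inequality for each fixed $z$. With $Y=\sum_{i,j}r_{ij}(L_{ij})^2$, the last expression is at most $4p\|Y^{1/2}\|_p\le4p\|Y\|_p^{1/2}$. This proves (3.1).

Let $V=\sum_{i,j}h_{ij}(L_{ij})^2$ and $v=\|V\|_p^{1/2}$. Then $\mathbb EV=s^2\le v^2$. We apply (3.1) to $r_{ij}=h_{ij}^2-\mathbb Eh_{ij}^2$. Since $|h_{ij}|\le1$,

$$
r_{ij}^2\le h_{ij}^4+(\mathbb Eh_{ij}^2)^2\le h_{ij}^2+\mathbb Eh_{ij}^2 .
$$

Hence

$$
\|V-s^2\|_p\le4p\,\|V+s^2\|_p^{1/2}\le4\sqrt2\,pv\le6pv .
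$$

Thus $v^2\le s^2+6pv$, which gives $v\le s+6p$. Applying (3.1) to $r_{ij}=h_{ij}$ finishes the proof. ∎

### 3.3 Product distributions of bounded density

If the distribution of $z$ has bounded density, then the values $L_{ij}(z)$ are close to uniform, in the strong sense that the *sum* of all $m^2$ distances is small.

**Lemma 3.3.** *Let $p\ge2$, and let $g$ be a density on assignments with $g\le e^p$. Let $\psi_{ij}$ be the density on $\mathbb Z_q$ of $L_{ij}(z)$ when $z$ is drawn according to $g$. Then*

$$
\sum_{i,j}\delta(\psi_{ij})\le361\,p^2 .
$$

*Proof.* Let $\Delta$ denote the sum. Define

$$
w_{ij}=\frac{\sqrt{\psi_{ij}}-1}{\sqrt{\psi_{ij}}+1},\qquad h_{ij}=\tfrac12\,(w_{ij}-\mathbb Ew_{ij}).
$$

We have $|w_{ij}|\le1$ and $\mathbb Ew_{ij}^2\le\delta(\psi_{ij})$. So $h_{ij}$ has mean zero, takes values in $[-1,1]$, and satisfies $\mathbb Eh_{ij}^2\le\delta(\psi_{ij})/4$. Moreover,

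$$
\mathbb E[\psi_{ij}h_{ij}]=\tfrac12\,\mathbb E[(\psi_{ij}-1)w_{ij}]=\tfrac12\,\delta(\psi_{ij}).
$$

Consequently $W(z)=\sum_{i,j}h_{ij}(L_{ij}(z))$ satisfies $\mathbb E[gW]=\Delta/2$.

Let $p'=p/(p-1)$. From $\mathbb Eg=1$ and $g\le e^p$ we get $\|g\|_{p'}\le e^{p(p'-1)/p'}=e$. By Hölder's inequality and Lemma 3.2,

$$
\Delta/2\le e\,\|W\|_p\le4ep\,\big(\sqrt\Delta/2+6p\big).
$$

Therefore $\Delta\le11p\sqrt\Delta+131p^2$, which forces $\sqrt\Delta\le19p$. ∎

**Lemma 3.4.** *Let $p\ge2$. Let $f$ be a density on games and $g$ a density on assignments, both bounded by $e^p$. Then*

$$
\mathbb E_{a,z}\big[f(a)\,g(z)\,\mathrm{val}_a(z)\big]\ \ge\ \frac{m^2-723\,p^2}{q}.
$$

*Proof.* Draw $a$ according to $f$ and, independently, $z$ according to $g$. Let $\varphi_{ij}$ be the density of $a_{ij}$, and let $\psi_{ij}$ be as in Lemma 3.3. Constraint $(i,j)$ is satisfied with probability $\frac1q\mathbb E[\varphi_{ij}\psi_{ij}]$.

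By Lemma 2.2(a) and subadditivity of entropy,

$$
\sum_{i,j}\delta(\varphi_{ij})\le\sum_{i,j}\mathbb E[\varphi_{ij}\log\varphi_{ij}]\le\mathbb E[f\log f]\le p .
$$

Summing Lemma 2.2(b) over all constraints and using Lemma 3.3, we obtain

$$
\sum_{i,j}\mathbb E[\varphi_{ij}\psi_{ij}]\ge m^2-2p-722p^2\ge m^2-723p^2. \qquad ∎
$$

### 3.4 Proof of Theorem 3.1

Note that $p\ge\log8>2$. Define

$$
M(a,z)=u(a)-\mathrm{val}_a(z),\qquad \mu=\mathbb EM=\mathbb Eu-\frac{m^2}q,\qquad D(a,z)=\frac q{m^2}\,\mathrm{val}_a(z).
$$

The function $D$ is the density of the pair $(a,z)$ when one randomly chosen constraint is forced to hold. We estimate $\mathbb E[DM]$ in two ways.

For every $a$ we have $\mathbb E_zD(a,z)=1$, so $\mathbb E[Du]=\mathbb Eu$. For every $z$, the variable $\mathrm{val}_a(z)$ is binomial with parameters $m^2$ and $1/q$. Thus

$$
\mathbb E[D\cdot\mathrm{val}]=\frac q{m^2}\,\mathbb E[\mathrm{val}^2]=\frac{m^2}q+1-\frac1q .
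$$

It follows that

$$
\mathbb E[DM]=\mu-1+\frac1q\le\mu-\frac12.\tag{3.2}
$$

Next, let $\lambda_t=\mathbb Ef_t\cdot\mathbb Eg_t$, so that $\sum_t\lambda_t=\mu$. Call $t$ *heavy* if $\lambda_t\ge1/(4(R+1))$. The remaining indices have total weight at most $1/4$, and they contribute nonnegatively to $\mathbb E[DM]$.

For heavy $t$, consider the densities $\bar f=f_t/\mathbb Ef_t$ and $\bar g=g_t/\mathbb Eg_t$. Since $f_t(a)g_t(z)\le M(a,z)\le B$ for all $a$ and $z$,

$$
\max\bar f\cdot\max\bar g\le B/\lambda_t\le e^p .
$$

Both maxima are at least $1$, so both are at most $e^p$. Lemma 3.4 gives $\mathbb E[Df_tg_t]\ge\lambda_t(1-723p^2/m^2)$. Summing over heavy indices,

$$
\mathbb E[DM]\ge\mu-\frac14-\frac{723\,p^2}{m^2}\,\mu.\tag{3.3}
$$

Together, (3.2) and (3.3) yield $\mu\ge m^2/(2892\,p^2)$. ∎

## 4 LP-Hardness of Densest $k$-Subgraph

### 4.1 The graph of a game

In this section $q=m\ge4$. For a frame $\sigma$ and a game $a$, let $H_a$ be the *label-extended graph*. It is bipartite, each side is a copy of $[m]\times\mathbb Z_m$, and the left vertex $(i,x)$ is adjacent to the right vertex $(j,y)$ exactly when $y-\sigma_{ij}(x)=a_{ij}$. The graph is $m$-regular.

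A dense subgraph of $H_a$ may use several labels of one variable, so it need not come from an assignment. We choose the frame to control all small subgraphs. Let $\beta(a)$ be the maximum number $e(U,W)$ of edges of $H_a$ between a set $U$ of $4m$ left vertices and a set $W$ of $4m$ right vertices. By regularity, $\beta(a)\le4m^2$.

**Lemma 4.1.** *There is a frame with $\mathbb E_a\,\beta(a)\le40\,m\log m$.*

*Proof.* Choose the $\sigma_{ij}$ independently and uniformly. For each fixed $a$, the maps $\pi_{ij}(x)=\sigma_{ij}(x)+a_{ij}$ are independent uniform permutations.

Fix $U$ and $W$. Let $U_i$ be the set of labels that $U$ uses for variable $i$, and define $W_j$ likewise. Then $e(U,W)=\sum_{i,j}X_{ij}$, where $X_{ij}=|\pi_{ij}(U_i)\cap W_j|$.

The number $2^{X_{ij}}$ counts the sets $T\subseteq U_i$ with $\pi_{ij}(T)\subseteq W_j$. A given $T$ has this property with probability at most $(|W_j|/m)^{|T|}$. Hence

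$$
\mathbb E\,2^{X_{ij}}\le(1+|W_j|/m)^{|U_i|}\le\exp(|U_i||W_j|/m).
$$

By independence, $\mathbb E\,2^{e(U,W)}\le\exp(|U||W|/m)=e^{16m}$. There are at most $m^{16m}$ pairs $(U,W)$, so Jensen's inequality gives

$$
\mathbb E_\sigma\,\beta(a)\le\log_2\big(m^{16m}e^{16m}\big)\le40\,m\log m ,
$$

where we used $m\ge4$. Averaging over $a$ and choosing the best frame proves the lemma. ∎

### 4.2 Proof of the lower bound in Theorem 1.1

Let $\gamma=\min\{k,n/k\}$. Every gap is at least $1$, so by choosing $c$ small we may assume $\gamma\ge8$. Put

$$
m=\lfloor\gamma/2\rfloor,\qquad b=\lfloor k/(2m)\rfloor .
$$

Then $m\ge4$, $b\ge1$ and $2mb\le k\le4mb$. Also $2m^2b\le mk\le n/2$ and $k\le n/2$. Fix the frame of Lemma 4.1.

**The instances.** Build $G_a$ from $H_a$ by replacing each vertex with $b$ nonadjacent copies and each edge with a complete bipartite graph. Add isolated vertices to reach $n$ vertices in total. There are at least $k$ of them.

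**The solutions.** For an assignment $z=(x,y)$, let $S(z)$ consist of all copies of the left vertices $(i,x_i)$ and the right vertices $(j,y_j)$, together with $k-2mb$ fixed isolated vertices. This set has size $k$, does not depend on $a$, and satisfies

$$
e_{G_a}(S(z))=b^2\,\mathrm{val}_a(z).\tag{4.1}
$$

**The optimum.** Let $S$ be any $k$-set. For a vertex $v$ of $H_a$, let $\theta_v\in[0,1]$ be the fraction of its copies that lie in $S$. Then

$$
e_{G_a}(S)=b^2\sum_{vv'\in E(H_a)}\theta_v\theta_{v'} ,
$$

and on each side the $\theta_v$ sum to at most $k/b\le4m$. The displayed sum is bilinear in the left and right vectors. The polytope $\{\theta\in[0,1]^{m^2}:\sum_v\theta_v\le4m\}$ has $0/1$ vertices, so the maximum of the sum is attained at $0/1$ vectors. Therefore

$$
\mathrm{OPT}(G_a)\le b^2\beta(a).\tag{4.2}
$$

**The LP value.** Consider a relaxation of size at most $R$ and gap $\rho$. If $\rho>m$, the claimed bound already holds. Otherwise set $u(a)=\mathrm{LP}(G_a)/b^2$. By (4.2),

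$$
0\le u(a)\le\rho\,\beta(a)\le4m^3 .
$$

By Lemma 2.1 and (4.1), the function $u(a)-\mathrm{val}_a(z)$ has a factorization as required in Theorem 3.1. With $p=\log(16(R+1)m^3)$, that theorem and Lemma 4.1 give

$$
\frac{m^2}{3000\,p^2}\le\mathbb E_a\,u(a)\le\rho\,\mathbb E_a\,\beta(a)\le40\,\rho\,m\log m .
$$

So $\rho\ge m/(120000\,p^2\log m)$. Since $m\ge\gamma/4$ and $p=O(\log(Rn))$, the lower bound follows. ∎

## 5 Upper Bound

We compare (1.1) with two elementary procedures, versions of which appear in [15]. This completes the proof of Theorem 1.1.

**Lemma 5.1.** *The integrality gap of (1.1) is at most $\min\{k,6n/k\}$.*

*Proof.* Let $\Lambda$ be the value of a feasible solution. The constraints imply $\Lambda\le\min\{|E(G)|,\binom k2\}$. Any $\lfloor k/2\rfloor$ edges fit into a set of $k$ vertices, so $\mathrm{OPT}(G)\ge\min\{|E(G)|,(k-1)/2\}$. Hence $\Lambda\le k\cdot\mathrm{OPT}(G)$.

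For the second bound, let $d_1\ge\dots\ge d_n$ be the degrees of $G$. Then

$$
\Lambda\le\tfrac12\sum_v\deg(v)\,x_v\le\tfrac12(d_1+\dots+d_k).
$$

Let $T$ consist of the $\lfloor k/2\rfloor\ge k/3$ vertices of largest degree. At least $(d_1+\dots+d_k)/6\ge\Lambda/3$ edges meet $T$. Extend $T$ to a $k$-set uniformly at random. Each of these edges lies inside the resulting set with probability at least $k/(2n)$. Thus $\mathrm{OPT}(G)\ge k\Lambda/(6n)$. ∎

## 6 LP-Hardness of Max 2-CSP and the Grothendieck Problem

In this section every $\sigma_{ij}$ is the identity, so the constraints are the linear equations $y_j-x_i=a_{ij}$. In both lower bounds we consider a relaxation of size at most $R$ and gap $\rho$. We may assume $\rho\le m$, since otherwise the claim is immediate. We apply Theorem 3.1 with $B=m^3$ and $p=\log(4(R+1)m^3)$.

### 6.1 Max 2-CSP and unique games

*Proof of Theorem 1.2(i).* Let $m=\lfloor\nu/2\rfloor$, leaving one variable unused if $\nu$ is odd. For each assignment $z$,

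$$
\mathbb E_a\,2^{\mathrm{val}_a(z)}=(1+1/q)^{m^2}\le e^{m^2/q}.
$$

There are $q^{2m}$ assignments, so Jensen's inequality gives

$$
\mathbb E_a\,\mathrm{OPT}(a)\le\frac{m^2/q+2m\log q}{\log2}.
$$

Take $u(a)=\mathrm{LP}(a)\le\rho m^2\le m^3$. Lemma 2.1 and Theorem 3.1 give $\mathbb E_a\mathrm{LP}(a)\ge m^2/(3000p^2)$. Therefore

$$
\rho\ge\frac{\log2}{3000\,p^2\,\big(1/q+2(\log q)/m\big)},
$$

which implies the stated lower bound.

For the upper bound, use the LP with a distribution $\mu_i$ on the labels of each variable and a distribution $\mu_{ij}$ for each pair of variables, with marginals $\mu_i$ and $\mu_j$. Its objective is the sum, over the constraints, of the probability of being satisfied.

The LP value is at most the number of constraints that are individually satisfiable. The pairs of variables can be split into at most $\nu$ matchings, and the satisfiable constraints in one matching can be satisfied together. So the gap is at most $\nu$.

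Now label the variables independently, drawing the label of variable $i$ from the average of $\mu_i$ and the uniform distribution. Variables $i,j$ receive labels $x,y$ with probability at least $\mu_i(x)/(4q)\ge\mu_{ij}(x,y)/(4q)$. So the gap is also at most $4q$. ∎

### 6.2 The Grothendieck problem

*Proof of Theorem 1.2(ii).* Let $q=2$, and put $A_{ij}=(-1)^{a_{ij}}$, $s_i=(-1)^{x_i}$ and $t_j=(-1)^{y_j}$. Then

$$
\sum_{i,j}A_{ij}s_it_j=2\,\mathrm{val}_a(z)-m^2 .
$$

Take $u(a)=(\mathrm{LP}(A)+m^2)/2\le m^3$. Lemma 2.1 and Theorem 3.1 give $\mathbb E\,\mathrm{LP}(A)\ge m^2/(1500p^2)$.

The optimum is the maximum of $4^m$ random variables, each a sum of $m^2$ independent signs. The standard bound for maxima of subgaussian variables [6, Section 2.5] gives

$$
\mathbb E\,\mathrm{OPT}(A)\le\sqrt{2m^2\log4^m}\le2m^{3/2}.
$$

Hence $\rho\ge\sqrt m/(3000p^2)$.

For the upper bound, relax the matrix $(s_it_j)$ to the cube $[-1,1]^{m\times m}$. The LP value is $\sum_{i,j}|A_{ij}|$. Choose $t$ uniformly at random, and let $s_i$ be the sign of $X_i=\sum_jA_{ij}t_j$. Since $\mathbb EX_i^4\le3(\mathbb EX_i^2)^2$, Hölder's inequality gives $\mathbb E|X_i|\ge\|X_i\|_2/\sqrt3$. Consequently

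$$
\mathrm{OPT}(A)\ge\frac1{\sqrt3}\sum_i\Big(\sum_jA_{ij}^2\Big)^{1/2}\ge\frac1{\sqrt{3m}}\sum_{i,j}|A_{ij}|. \qquad ∎
$$

## 7 Discussion and Open Problems

Theorem 1.1 concerns relaxations whose feasible region is independent of the graph. It is not a computational hardness result, and it does not apply to the LP of [3]. That LP imposes constraints $\sum_{v\in N_G(u)}x_{uv}\ge d\,x_u$ for a guessed minimum degree $d$, and then lifts them. The theorem shows that some such dependence on the graph is necessary: without it, polynomial-size LPs are worse than polynomial-time algorithms by a factor $n^{1/4-\varepsilon}$, for every fixed $\varepsilon>0$.

Our bounds are tight up to polylogarithmic factors for relaxations of polynomial or quasi-polynomial size. We do not determine the trade-off at size $2^{n^\tau}$ for fixed $\tau>0$, where Theorem 1.1 gives a gap of $n^{1/2-2\tau-o(1)}$. The quadratic dependence on $p$ in Lemma 3.3 cannot be improved, as one sees for $q=2$ by fixing $\Theta(p)$ variables on each side. A sharper trade-off may therefore require planting several constraints at once.
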